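\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\on}{\mathbf{1}_+}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Solving the wave maps equation with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global solutions to the $(1+1)$-dimensional wave maps equation forced by space-time white noise, for every closed Riemannian target and all smooth initial data, with or without damping. They are the limits of the classical solutions driven by mollified noise. No divergent counterterm is needed. For the canonical noise there is no counterterm at all, and the limit does not depend on the mollifier. We characterise it as the unique solution of a system of It\^o equations along light rays, in which the curvature of the target produces a drift.

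The proof treats one null coordinate as time and the other as space. We expand the velocity to second order in the noise and bound the remainder by controlled rough paths in the space variable. The rough path norms needed for this are recovered by exchanging the two coordinates.
\end{abstract}

\tableofcontents

\section{Introduction}

This article constructs global solutions to the wave maps equation in one space dimension when the forcing is space-time white noise. Formally, the equation reads
\begin{equation}\label{e:SWM}
\nabla_t\p_t\phi-\nabla_x\p_x\phi+2\lambda\,\p_t\phi=F(\phi)+\sum_{l=1}^m\sigma_l(\phi)\,\xi^l ,
\qquad \phi\colon\R_+\times\R\to M .
\end{equation}
Here $M$ is a smooth compact Riemannian manifold without boundary, of dimension $n\ge1$, and $\nabla$ is its Levi-Civita connection. The vector fields $F,\sigma_1,\dots,\sigma_m$ are smooth and $\lambda\in\R$. The $\xi^l$ are independent white noises with covariance $2\delta(t-t')\delta(x-x')$; the factor $2$ will disappear in null coordinates.

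We embed $M$ isometrically in $\R^D$ and write $P$ for the orthogonal projection onto its tangent spaces. The main example is the \emph{canonical noise}, where $m=D$ and $\sigma_l=Pe_l$. On the unit sphere, with $F=0$, it gives
\[
\p_t^2\phi-\p_x^2\phi+2\lambda\,\p_t\phi=\bigl(|\p_x\phi|^2-|\p_t\phi|^2\bigr)\phi+\xi-\langle\xi,\phi\rangle\phi .
\]
For $\lambda>0$ this is the Langevin equation of an elastic string in $M$ coupled to a heat bath. It is the hyperbolic counterpart of the geometric stochastic heat equation of \cite{BGHZ}.

As written, \eqref{e:SWM} has no meaning. In the linear case the solution is a rotated Brownian sheet, so one expects only H\"older regularity below $\frac12$. The nonlinearity then multiplies two distributions and a rough coefficient, much as in the KPZ equation. In addition, the wave propagator does not make the nonlinear part of the solution any smoother than the linear part, see \cite{BLS}.

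Existing results for \eqref{e:SWM} concern smoother noise. Brze\'zniak and Ondrej\'at \cite{BO07,BO11,BO13} constructed global solutions when the noise is white in time and coloured in space, so that the energy stays locally finite. Brze\'zniak and Rana \cite{BR} obtained local solutions below the energy space for a fractional Brownian sheet with Hurst indices above $\frac34$. Brownian regularity has been reached for the \emph{unforced} equation with random data. Bringmann, L\"uhrmann and Staffilani \cite{BLS} proved local well-posedness for general targets. Global dynamics were obtained for spheres by compactness in \cite{BJ}, and for Lie groups in \cite{Bri}. In these works the solution is built from waves depending on one null variable each, whereas the forcing in \eqref{e:SWM} is rough in both. The theory of rough sheets \cite{CG} was designed for such forcing, but it leaves the solution of wave equations open. See \cite{CLO} for a recent approach to stochastic wave equations by controlled paths.

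The closest earlier work is that of Norris \cite{Nor}. He developed a two-parameter stochastic calculus in which hyperbolic systems with nonlinearities of the present type can be solved locally from data on two characteristics. He used it to construct Brownian sheets and Ornstein--Uhlenbeck processes in manifolds. We follow him in describing a manifold-valued field by its semimartingale decompositions along two families of lines. To our knowledge, however, it has not been shown there or elsewhere, even for short times, that classical solutions of \eqref{e:SWM} with a curved target converge when the noise tends to white noise.

We prove this convergence for all times. Let $\varrho\in C_c^\infty(\R^2)$ have integral $1$. Set $\varrho_\eps=\eps^{-2}\varrho(\cdot/\eps)$, $\xi_\eps=\varrho_\eps*\xi$, $\check\varrho=\varrho(-\,\cdot)$, and
\[
c_\varrho=\int_{|x|<t}(\varrho*\check\varrho)(t,x)\,dt\,dx ,\qquad
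F_\varrho=F-c_\varrho\sum_l\nabla_{\sigma_l}\sigma_l .
\]
Given smooth data $(\phi_0,\phi_1)\colon\R\to TM$, let $\phi^\eps$ be the global smooth solution of
\begin{equation}\label{e:SWMeps}
\nabla_t\p_t\phi^\eps-\nabla_x\p_x\phi^\eps+2\lambda\,\p_t\phi^\eps=F_\varrho(\phi^\eps)+\sum_l\sigma_l(\phi^\eps)\,\xi^l_\eps ,
\qquad(\phi^\eps,\p_t\phi^\eps)|_{t=0}=(\phi_0,\phi_1).
\end{equation}

\begin{theorem}\label{t:main}
For all smooth data $(\phi_0,\phi_1)$ there is a continuous random field $\phi\colon\R_+\times\R\to M$, independent of $\varrho$, such that
\[
\lim_{\eps\to0}\E\|\phi^\eps-\phi\|_{C^\alpha(\mathcal K)}^p=0
\]
for every $\alpha\in(0,\frac12)$, every $p\in[1,\infty)$ and every compact rectangle $\mathcal K\subset\R_+\times\R$. The same holds if $\phi^\eps$ starts from smooth deterministic data which converge to $(\phi_0,\phi_1)$ in $C^\infty_{\rm loc}$.
\end{theorem}

By a diagonal argument, the last assertion shows that $\phi$ depends continuously on the data.

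\begin{remark}
The counterterm in $F_\varrho$ does not depend on $\eps$. For the canonical noise it vanishes, since $\sum_l\nabla_{Pe_l}Pe_l=0$. If $\varrho$ is a product of functions of the two null coordinates, then $c_\varrho=\frac14$. This is the two-parameter Stratonovich correction found by Hajek \cite{Haj}.
\end{remark}

The limit also has a description which does not involve any approximation.

\begin{theorem}\label{t:structure}
For every $T>0$, the It\^o system of Definition~\ref{d:sol} has a unique solution, and its first component agrees with $\phi$ on $\{t\ge0,\ t+|x|\le T\}$. In particular, $\phi$ is a semimartingale along every light ray. For the canonical noise, its quadratic variation along a ray is
\[
d\langle\phi,\phi\rangle=\vartheta(t)\,P(\phi)\,dt ,\qquad\vartheta(t)=\int_0^te^{-2\lambda s}\,ds ,
\]
and almost surely there is no non-empty open set on which $\phi$ is of class $H^1$.
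\end{theorem}

The method comes from Hairer's solution of the KPZ equation \cite{KPZ}, see also \cite{RoughSPDE}. There, a finite expansion in the noise isolates the terms that need a Gaussian computation. The rest is estimated by the controlled rough paths of Gubinelli \cite{Gub}, applied in the \emph{space} variable. We do the same, with one null coordinate in the role of space. One difference is that the reference rough path is not an explicit function of the noise: it is the unknown solution, restricted to a light ray. We obtain bounds on it from the same expansion with the two null coordinates exchanged. The resulting inequalities are linear, because parallel transport is an isometry. This is why the solutions are global, and no invariant measure is used.

Section~\ref{s:ideas} introduces the limiting system and reduces both theorems to two propositions. Section~\ref{s:rough} contains the rough path bounds and Section~\ref{s:exp} the expansion. The two propositions are proved in Sections~\ref{s:bounds} and~\ref{s:stab}. The Gaussian computations are in the appendix.

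\subsection{Notation}

We write $S$ for the second fundamental form, so that $\p V=\nabla V+S(\p\gamma,V)$ for a tangent field $V$ along a curve $\gamma$. The curvature is $R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$. For a bilinear map $B$ and a tensor $\Sigma=\sum_iV_i\otimes V_i'$, we put
\[
B\langle\Sigma\rangle=\sum_iB(V_i,V_i'),\qquad R\langle\Sigma\rangle V=\sum_iR(V,V_i)V_i' .
\]
Thus $R\langle P\rangle=\mathrm{Ric}$. The index $l$ is always summed, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$.

Constants may depend on the coefficients, on $\varrho$, on $T$ and on local bounds for the data. They never depend on $\eps$, which is assumed small. They depend on $p$ only when written $C_p$. A family of events has \emph{overwhelming probability} if their complements have probability $O(\eps^k)$ for every $k$.

\section{The limiting equation and ideas of proof}\label{s:ideas}

\subsection{Null coordinates}

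Fix $T>0$ and set $u=\frac12(t-x+T)$, $v=\frac12(t+x+T)$. The set $\{|t|+|x|\le T\}$ becomes the square $Q=[0,T]^2$, and $\xi$ becomes a standard white noise $W(du,dv)$. Let $\cF_u$ and $\bar\cF_v$ be the completed $\sigma$-fields generated by $W$ on $(-\infty,u]\times\R$ and on $\R\times(-\infty,v]$.

We regard $\varrho$ as a density in the new coordinates. Except at one point in the proof of Theorem~\ref{t:main}, we assume that it is supported in $[0,1]^2$. Then $\xi_\eps(u,\cdot)$ is $\cF_u$-measurable and independent of $\cF_{u-\eps}$, and likewise in $v$. The covariance $\Gamma_\eps=\varrho_\eps*\check\varrho_\eps$ is even and supported in $[-\eps,\eps]^2$, and
\begin{equation}\label{e:Gamma}
|\Gamma_\eps|\lesssim\eps^{-2},\qquad\int_{\R_+\times\R}\Gamma_\eps=\tfrac12,\qquad\int_{\R_+\times\R_+}\Gamma_\eps=c_\varrho .
\end{equation}

Extend $\phi^\eps$ to $t<0$ by solving \eqref{e:SWMeps} with zero right-hand side. With $\on=\mathbf 1_{\{u+v\ge T\}}$, the function $\phi=\phi^\eps$ then satisfies
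\begin{equation}\label{e:null}
\nabla_u\p_v\phi=\nabla_v\p_u\phi=-\lambda(\p_u\phi+\p_v\phi)+\on\bigl(F_\varrho(\phi)+\sigma_l(\phi)\xi^l_\eps\bigr).
\end{equation}
It is $C^1$, smooth on each of the two closed half-planes, and deterministic where $u+v\le T$. By finite speed of propagation it is adapted to both filtrations.

Let $\Xi=1+\sup_{[-1,T]^2}(|\xi_\eps|+|D\xi_\eps|)$. Standard Gaussian bounds give $\|\Xi\|_p\le C_p\eps^{-5/2}$. By \eqref{e:null}, both $\p_v|\p_u\phi|$ and $\p_u|\p_v\phi|$ are at most $C(|\p_u\phi|+|\p_v\phi|+\Xi)$. Gronwall's lemma therefore yields
\begin{equation}\label{e:crude}
|\p_u\phi|+|\p_v\phi|\lesssim\Xi,\qquad|\p_u\p_v\phi|\lesssim\Xi^2\qquad\text{on }[-1,T]^2 .
\end{equation}
This is also the usual reason why $\phi^\eps$ exists globally.

\subsection{An It\^o system along light rays}

On each line $u=\text{const}$ we define a frame $A\colon\R^n\to T_\phi M$, a tensor $q\in\R^n\otimes\R^n$ and a vector $\beta\in\R^n$ by
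\begin{equation}\label{e:aux}
\begin{gathered}
\nabla_vA=-\lambda A,\qquad\p_vq=\on\,(A^{-1}\sigma_l)\otimes(A^{-1}\sigma_l),\qquad\Sigma=AqA^*,\\
\p_v\beta=A^{-1}\Bigl(\on F-\lambda\,\p_v\phi+\tfrac12R\langle\Sigma\rangle\p_v\phi\Bigr).
\end{gathered}
\end{equation}
On the line $v=0$, we take for $A$ a parallel orthonormal frame, and we set $q=0$ and $\beta=a_0:=A^{-1}\p_u\phi$. For $u\le T$ these boundary values are smooth and deterministic. Since $e^{\lambda v}A$ is orthonormal, $A^{-1}=e^{2\lambda v}A^*$, and $|q|\le C_*$ on $[-1,T]^2$ for some constant $C_*$.

Write $\Theta=(\phi,A,q,\beta)$. In ambient coordinates, \eqref{e:aux} takes the form
\begin{equation}\label{e:ODE}
\p_v\Theta=G(v,\Theta)\,\p_v\phi+g,\qquad g=g_0(v,\Theta)+\on\,g_1(v,\Theta).
\end{equation}
The $\phi$-component of $G$ is the identity. The functions $G,g_0,g_1$ are smooth and \emph{do not depend on $\beta$}. The other three components of $\Theta$ stay in a fixed compact set, so we may assume that all derivatives of $G,g_0,g_1$ are bounded.

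Exchanging $u$ and $v$ defines $\bar\Theta=(\phi,\bar A,\bar q,\bar\beta)$, with boundary values $\bar\Theta_0(v)$ on $u=0$. It solves
\[
\p_u\bar\Theta=\bar G\,\p_u\phi+\bar g,\qquad\bar G=G(u,\bar\Theta),\quad\bar g=g_0(u,\bar\Theta)+\on\,g_1(u,\bar\Theta).
\]
We call the result of exchanging $u$ with $v$, and barred with unbarred objects, the \emph{mirror image} of a statement. Every estimate below holds together with its mirror image.

Let $\bar G'(V,V')=(\p_\Theta G\cdot GV)V'$, evaluated at $(u,\bar\Theta)$, and define
\begin{equation}\label{e:Hb}
\begin{split}
H_l(r,y,v)&=(\bar GA)(r,v)\,\bigl(A^{-1}\sigma_l(\phi)\bigr)(r,y),\\
b&=\bar G\Bigl(A\beta+\tfrac12S\langle\Sigma\rangle\Bigr)+\tfrac12\bar G'\langle\Sigma\rangle .
\end{split}
\end{equation}
The limiting system consists of the equation
\begin{equation}\label{e:Ito}
\bar\Theta(u,v)=\bar\Theta_0(v)+\int_0^u\!\!\int_0^v\on(r,y)\,H_l(r,y,v)\,W^l(dr,dy)+\int_0^u(b+\bar g)(r,v)\,dr
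\end{equation}
and its mirror image. The stochastic integral in \eqref{e:Ito} is a Walsh integral \cite{Wal} for the filtration $(\cF_r)$.

\begin{definition}\label{d:sol}
A pair $(\Theta,\bar\Theta)$ of random fields on $Q$ with the same first component is \emph{admissible} if:
\begin{itemize}
\item it is predictable for both filtrations;
\item at each point, almost surely, $\phi\in M$, the frames $e^{\lambda v}A$ and $e^{\lambda u}\bar A$ are orthonormal frames of $T_\phi M$, and $|q|,|\bar q|\le C_*$;
\item $\sup_Q(\|\beta\|_2+\|\bar\beta\|_2)<\infty$.
\end{itemize}
Its \emph{defect} is the supremum over $Q$ of the $L^2(\Omega)$-distance between the two sides of \eqref{e:Ito}, plus the same quantity for the mirror image. A \emph{solution} is an admissible pair with zero defect.
\end{definition}

\begin{remark}
The first component of \eqref{e:Ito} says that $\phi(\cdot,v)$ is a semimartingale in $M$ with quadratic variation $\Sigma\,du$ and covariant drift $A\beta$. The other components say that the mirror image of \eqref{e:aux} holds in the Stratonovich sense. For the canonical noise, the curvature term in \eqref{e:aux} is $\frac12\vartheta(t)\mathrm{Ric}(\p_v\phi)$. A Ricci drift of the same origin occurs in Driver's flow on path space \cite{Dri}. For a flat target and $\lambda=0$, the system reduces to the mild form of the semilinear stochastic wave equation.
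\end{remark}

\subsection{Convergence of the classical solutions}

Let $(\Theta^\eps,\bar\Theta^\eps)$ be the pair obtained from $\phi^\eps$ by solving the ordinary differential equations above. Most of the article is devoted to the following result.

\begin{proposition}\label{p:consistent}
The pairs $(\Theta^\eps,\bar\Theta^\eps)$ are admissible and their defects tend to $0$. For every $p\ge2$ and all $z,z'\in Q$,
\begin{gather}
\limsup_{\eps\to0}\,\sup_Q\bigl(\|\beta^\eps\|_p+\|\bar\beta^\eps\|_p\bigr)\le C\sqrt p,\label{e:beta}\\
\|\phi^\eps(z)-\phi^\eps(z')\|_p\le C_p|z-z'|^{1/2}.\label{e:holder}
\end{gather}
\end{proposition}

Here is the idea. We read \eqref{e:null} as an evolution in the time $u$ for the curve $\phi(u,\cdot)$. The velocity $\p_u\phi$ is an explicit integral along this curve, and it is affine in the noise. We expand it around the curve at time $u-2\eps$, as in the classical proof of the Wong--Zakai theorem \cite{IW}. The successive terms should have sizes $\eps^{-1/2}$, $1$ and $\eps^{1/2}$. The first gives the stochastic integral, the mean of the second contributes to the drift, and the third is negligible.

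These terms are iterated integrals in $v$, however, and their integrands are not independent of the noise. A bound by total variation would lose a factor $\eps^{-1/2}$ at each integration. Controlled rough paths in $v$ remove this loss. (For the related construction of Driver's flow by rough paths, see \cite{Bai}.)

The second ingredient is a stability property of the limiting system.

\begin{proposition}\label{p:stable}
Consider two sequences of admissible pairs whose defects tend to $0$ and for which $\sup_Q(\|\beta\|_2+\|\bar\beta\|_2)$ stays bounded. Assume that the first sequence satisfies \eqref{e:beta} for all $p\ge2$. Then the difference of the two sequences tends to $0$ in $L^2(\Omega)$, uniformly on $Q$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:structure}]
By the two propositions, $(\Theta^\eps,\bar\Theta^\eps)$ is Cauchy for the norm $\sup_Q\|\cdot\|_2$. Its pointwise almost sure limit along a rapidly converging subsequence is admissible and satisfies $\|\beta\|_p+\|\bar\beta\|_p\le C\sqrt p$. The functions $H_l$ and $\bar g$ are Lipschitz in the bounded components, and $b$ is affine in $\beta$ with coefficients of the same kind. Hence the limit has zero defect.

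Proposition~\ref{p:stable}, applied to constant sequences, shows that the solution is unique. Since $\varrho$ does not appear in the system, the limit does not depend on it.

As $M$ is bounded, $\sup_Q\|\phi^\eps-\phi\|_p\to0$ for every $p$. Interpolation with \eqref{e:holder} and Kolmogorov's criterion give a continuous version of $\phi$ and convergence in $L^p(\Omega;C^\alpha(Q))$. Since $T$ is arbitrary, this defines $\phi$ on $\R_+\times\R$. If the data depend on $\eps$, all our bounds remain uniform. The boundary values can then be chosen to converge, so they only add $o(1)$ to the defect.

Now let $\varrho$ be a general mollifier. After multiplying $\eps$ by a constant, we have $\xi_\eps=\tilde\varrho_\eps*\tau_\eps\xi$. Here $\tilde\varrho$ is supported in $[0,1]^2$, $c_{\tilde\varrho}=c_\varrho$, and $\tau_\eps$ is a translation by $O(\eps)$. Translations preserve the law of $\xi$, so $\phi^\eps-\phi[\tau_\eps\xi]\to0$ in $L^p(\Omega;C^\alpha(Q))$. They also act strongly continuously on $L^p$ functionals of $\xi$ with values in a separable Banach space, as one sees by approximation with cylinder functions. Applying this to the closure of the smooth functions in $C^\alpha(Q)$ gives $\phi[\tau_\eps\xi]\to\phi[\xi]$.

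Finally, for the canonical noise, \eqref{e:aux} gives $q=\int_{T-u}^ve^{2\lambda y}dy\,\mathrm{Id}$ when $t\ge0$, and so $\Sigma=\vartheta(t)P(\phi)$. On each fixed ray, $\phi$ is therefore almost surely of unbounded variation on every interval. By Fubini's theorem, almost surely this holds for almost every ray, which excludes $H^1$ regularity on any open set.
\end{proof}

\section{Rough path bounds along a light ray}\label{s:rough}

In Sections~\ref{s:rough}--\ref{s:bounds} we drop the superscript $\eps$ from $\phi$, $\Theta$ and $\bar\Theta$. We write
\[
\gamma_r=\phi(r,\cdot),\qquad r_-=r-2\eps,\qquad K=\eps^{-\kappa}.
\]
Finitely many powers $K^C$ will appear, with exponents $C$ that do not depend on $\kappa$, $p$ or $\eps$. We fix $\kappa>0$ so small that each of them is at most $\eps^{-1/16}$.

\subsection{Controlled paths}

For a Lipschitz path $Z$ on $[0,v]$, with $v\le T$, let $Z_{s,s'}=Z(s')-Z(s)$ and $\mathbb Z_{s,s'}=\int_s^{s'}Z_{s,y}\otimes dZ(y)$. Its rough path norm is
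\[
\tn{Z}_v=\sup_{0\le s<s'\le v}\frac{|Z_{s,s'}|+|\mathbb Z_{s,s'}|^{1/2}}{|s'-s|^{1/2}} .
\]
For a continuous path $f$, let $\|f\|_Z$ be the infimum, over all paths $f'$, of
\[
\sup|f|+\sup|f'|+\sup_{s<s'}\frac{|f'_{s,s'}|}{|s'-s|^{1/2}}+\sup_{s<s'}\frac{|f_{s,s'}-f'(s)Z_{s,s'}|}{|s'-s|}.
\]
We use the following standard estimates from \cite{Gub} and \cite[Chapters 4, 7 and 8]{FH}. All integrals are ordinary Stieltjes integrals, with which rough integrals agree when $Z$ is Lipschitz.

\begin{lemma}\label{l:gub}
Let $L\ge1$ and $\tn Z_v\le L$.
\begin{enumerate}
\item One has $\|f_1f_2\|_Z\lesssim L^C\|f_1\|_Z\|f_2\|_Z$. If $h\in C_b^2$, then $\|h(f)\|_Z\lesssim L^C(1+\|f\|_Z)^2$.
\item One has $\|\int_0^\cdot f\otimes dZ\|_Z\lesssim L^C\|f\|_Z$, as well as
\[
|f_{s,s'}|\lesssim L\|f\|_Z|s'-s|^{1/2},\qquad\Bigl|\int_s^{s'}f_{s,y}\otimes dZ(y)\Bigr|\lesssim L^C\|f\|_Z|s'-s| .
\]
\item If $df=V(f)\,dZ$ with $V\in C_b^3$, and $f$ stays in a fixed compact set, then $\|f\|_Z\lesssim L^C$.
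\end{enumerate}
\end{lemma}

The polynomial dependence in the last item is seen as follows. On intervals of length at most $cL^{-2}$, the local theory gives $|f_{s,s'}|\lesssim L|s'-s|^{1/2}$ and $|f_{s,s'}-V(f(s))Z_{s,s'}|\lesssim L^2|s'-s|$. On longer intervals the same two bounds follow from the boundedness of $f$.

\subsection{The velocity and its derivatives}

An \emph{input} is a quadruple $\zeta=(a,c,\ell,w)$. Here $a\in\R^n$, $c\in\R$, and $\ell$ and $w$ are Lipschitz paths on $[0,T]$ with values in $\R$ and $\R^m$. With $\gamma=\gamma_r$ and $A=A(r,\cdot)$, define
\begin{equation}\label{e:J}
J_r[\zeta](v)=A(v)\Bigl(a+\int_0^vA^{-1}\bigl(\sigma_l(\gamma)\,dw^l+F_\varrho(\gamma)\,d\ell-c\lambda\,d\gamma\bigr)\Bigr).
\end{equation}
We identify a path $w$ with the input $(0,0,0,w)$. Put
\[
w_r=\int_0^\cdot(\on\xi_\eps)(r,y)\,dy,\qquad\ell_r=\int_0^\cdot\on(r,y)\,dy,\qquad\eta^0_r=(a_0(r),1,\ell_r,0),\qquad\eta_r=\eta_r^0+w_r .
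\]
Note that $w_r=0$ for $r\le0$. Integrating \eqref{e:null} in $v$ gives
\begin{equation}\label{e:vel}
\p_r\gamma_r=J_r[\eta_r].
\end{equation}

An \emph{expression of degree $k$} is a formula $\Phi[\zeta_1,\dots,\zeta_k]$ for a path on $[0,T]$, linear in each input, of the following kind. It is built from smooth functions of $(y,\gamma(y),A(y))$ and from the components $a,c$ of the inputs. One is allowed finitely many sums, products, and integrations $\int_0^\cdot$ against $dy$, $d\gamma$, or the components $d\ell,dw$ of the inputs. We write $\Phi_r$ for its value on the line $u=r$. For example, $J$ has degree $1$.

\begin{lemma}\label{l:der}
For every expression $\Phi$ of degree $k$ there is an expression $\Phi'$ of degree $k+1$ such that, for fixed inputs,
\[
\p_r\Phi_r[\zeta_1,\dots,\zeta_k]=\Phi'_r[\zeta_1,\dots,\zeta_k,\eta_r].
\]
When the first input of $J'$ is a path $w$, one can take
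\begin{equation}\label{e:Jprime}
J'[w,\zeta]=S(J[\zeta],J[w])+A\int_0^\cdot A^{-1}\bigl(R(d\gamma,J[\zeta])J[w]+\nabla_{J[\zeta]}\sigma_l\,dw^l\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla_v\nabla_rA=-\lambda\nabla_rA+R(\p_v\gamma,\p_r\gamma)A$, and $\nabla_rA=0$ at $v=0$. Hence
\[
\p_rA=S(J[\eta_r],A)+A\int_0^\cdot A^{-1}R(d\gamma,J[\eta_r])A .
\]
Moreover $\p_r(d\gamma)=dJ[\eta_r]$ by \eqref{e:vel}, and \eqref{e:J} shows that
\[
dJ[\zeta]=S(d\gamma,J[\zeta])-\lambda J[\zeta]\,dy+\sigma_l\,dw^l+F_\varrho\,d\ell-c\lambda\,d\gamma .
\]
The first claim follows from these identities and the Leibniz rule. For the second, apply $\nabla_r$ to the equation $\nabla_vJ[w]=-\lambda J[w]+\sigma_l\,\p_vw^l$. This gives
\[
\nabla_v\nabla_rJ[w]=-\lambda\nabla_rJ[w]+R(\p_v\gamma,\p_r\gamma)J[w]+\nabla_{\p_r\gamma}\sigma_l\,\p_vw^l .
\]
Now integrate in $v$, using $J[w](0)=0$.
\end{proof}

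\subsection{Bounds on the expressions}

For $(u,v)\in Q$, let $\chi(u,v)$ be the indicator of the event that
\[
\tn{\phi(r,\cdot)}_v\le K\ \text{ for all }r\in[0,u],\qquad\tn{\phi(\cdot,y)}_u\le K\ \text{ for all }y\in[0,v].
\]
Set $\chi=1$ if $u<0$ or $v<0$. Then $\chi$ is non-increasing in each variable and adapted to both filtrations. The next lemma is proved in the appendix.

\begin{lemma}\label{l:noise}
There is an event $\Omega_\eps$ of overwhelming probability on which $\Xi\le\eps^{-3}$ and the following bounds hold, together with their mirror images.
\begin{enumerate}
\item For all $r_1,r_2\le T$, one has $\tn{(\sqrt\eps w_{r_1},\sqrt\eps w_{r_2})}_T\le K$.
\item For all $r\ge-1$, $r+\eps\le r_1\le T$ and $0\le s<s'\le T$,
\[
\Bigl|\int_s^{s'}(\gamma_r)_{s,y}\otimes\sqrt\eps\,dw_{r_1}(y)\Bigr|\le K|s'-s|^{1/2}\Bigl(\sup_{y\in[s,s']}|(\gamma_r)_{s,y}|+|s'-s|\Bigr).
\]
\end{enumerate}
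\end{lemma}

The second bound only concerns noise which is independent of $\gamma_r$. To handle the noise which is correlated with $\gamma_r$, we propagate it along the evolution.

\begin{proposition}\label{p:expr}
Let $\Phi$ be an expression of degree $k$ and let $(u,v)\in Q$. On the event $\Omega_\eps\cap\{\chi(u_-,v)=1\}$ the following holds. Let $r,r_1,\dots,r_k\in[u_-,u]$, and let each $\zeta_i$ be either $w_{r_i}$ or $\eta^0_{r_i}$, the former for exactly $j$ indices. Then
\[
\bigl\|\Phi_r[\zeta_1,\dots,\zeta_k]\bigr\|_{C^{1/2}([0,v])}\lesssim K^C\eps^{-j/2}.
\]
\end{proposition}

\begin{proof}
For $r\in[-1,u]$ define
\[
\cN(r)=\sup_{r_1,r_2\in[r_-,T]}\tn{(\gamma_r,\sqrt\eps w_{r_1},\sqrt\eps w_{r_2})}_v .
\]
This is a continuous function of $r$. Let $Z$ be a path whose components are $y$, $\gamma_r$, and a bounded number of paths $\ell_{r_i}$ and $\sqrt\eps w_{r_i}$ with $r_i\ge r_-$. The norm $\tn\cdot$ only involves pairs of components, and $y$ and $\ell_{r_i}$ are $1$-Lipschitz. Hence $\tn Z_v\lesssim1+\cN(r)$.

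The triple $(y,\gamma_r,A)$ solves a differential equation driven by $(y,\gamma_r)$ and stays in a compact set. Lemma~\ref{l:gub} and multilinearity therefore give, for inputs with $r_i\ge r_-$,
\begin{equation}\label{e:ctrl}
\bigl\|\Phi_r[\zeta_1,\dots,\zeta_k]\bigr\|_Z\lesssim(1+\cN(r))^C\eps^{-j/2},
\end{equation}
provided that $Z$ contains the paths occurring in these inputs. It remains to show that $\cN\le C_0K$ on $[-1,u]$ for some constant $C_0$.

For $r\le0$ the curve $\gamma_r$ has bounded derivative, so this follows from the first bound of Lemma~\ref{l:noise}. Let $r\in(0,u]$, and assume that $\cN\le2C_0K$ on $[-1,r]$. Put $r_0=r-3\eps$ and take $r_1,r_2\in[r_-,T]$. Since $r_0\le u_-$, we have $\tn{\gamma_{r_0}}_v\le K$. Since $r_i\ge r_0+\eps$, Lemma~\ref{l:noise} and integration by parts give
\begin{equation}\label{e:start}
\tn{(\gamma_{r_0},\sqrt\eps w_{r_1},\sqrt\eps w_{r_2})}_v\le C_1K ,
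\end{equation}
with $C_1$ independent of $C_0$.

Now let $r'\in[r_0,r]$, and write $\gamma=\gamma_{r'}$ and $J=J_{r'}[\eta_{r'}]$. By \eqref{e:vel}, the $r'$-derivatives of
\[
\gamma_{s,s'},\qquad\int_s^{s'}\gamma_{s,y}\otimes d\gamma,\qquad\int_s^{s'}\gamma_{s,y}\otimes\sqrt\eps\,dw_{r_i}
\]
are, respectively,
\[
J_{s,s'},\qquad\int_s^{s'}\bigl(J_{s,y}\otimes d\gamma+\gamma_{s,y}\otimes dJ\bigr),\qquad\int_s^{s'}J_{s,y}\otimes\sqrt\eps\,dw_{r_i}.
\]
Because $r_i\ge r_-\ge r'_-$, we can apply \eqref{e:ctrl} at $r'$ with a path $Z$ that contains $\sqrt\eps w_{r_i}$. By Lemma~\ref{l:gub}, the first derivative is $O(K^C\eps^{-1/2}|s'-s|^{1/2})$. The other two are $O(K^C\eps^{-1/2}|s'-s|)$, after an integration by parts in the term containing $dJ$.

We integrate these bounds over $[r_0,r]$, which has length $3\eps$. As $K^C\eps^{1/2}\to0$, \eqref{e:start} yields $\cN(r)\le2C_1K$. Choosing $C_0\ge2C_1$, we conclude by continuity.
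\end{proof}

Outside $\Omega_\eps$ we only use \eqref{e:crude}. It bounds $\Theta$, $\bar\Theta$ and every expression evaluated at the inputs above by a fixed power of $\Xi$. Multiplied by the indicator of the complement of an event of overwhelming probability, such a quantity is $O(\eps^k)$ in every $L^p$, for every $k$. We refer to this as the \emph{crude bound}.

\section{Expansion of the velocity}\label{s:exp}

Fix $v\in[0,T]$. For $u\in[0,T]$ set
\[
I(u)=\bar G(u_-,v)\,J_{u_-}[w_u](v)=\int_0^vH_l(u_-,y,v)\,(\on\xi^l_\eps)(u,y)\,dy .
\]

\begin{proposition}\label{p:exp}
One has
\begin{equation}\label{e:exp}
\chi(u_-,v)\,\p_u\bar\Theta(u,v)=\chi(u_-,v)\bigl(I(u)+b(u_-,v)+\bar g(u,v)\bigr)+Y(u)+\cE(u).
\end{equation}
Here $Y(u)$ is $\cF_u$-measurable, $\E[Y(u)\,|\,\cF_{u_-}]=0$, and, uniformly in $(u,v)\in Q$,
\[
\|Y(u)\|_p\le C_p\eps^{-1/16},\qquad\|\cE(u)\|_p\le C_p\eps^{1/16}.
\]
\end{proposition}

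\begin{proof}
We evaluate all paths at $v$ and write $\bar G_r=\bar G(r,v)$. By \eqref{e:vel},
\[
\p_u\bar\Theta=\bar G_uJ_u[w_u]+\bar G_uJ_u[\eta_u^0]+\bar g .
\]
Define the bilinear term
\[
\Psi_r[w,w']=\bar G'_r\bigl(J_r[w'],J_r[w]\bigr)+\bar G_r\,J'_r[w,w'].
\]
We first work on $\Omega_\eps\cap\{\chi(u_-,v)=1\}$ and let $r,r_1\in[u_-,u]$. We use the equation $\p_r\bar\Theta=\bar G_r(J_r[w_r]+J_r[\eta^0_r])+\bar g$, together with Lemma~\ref{l:der} and Proposition~\ref{p:expr}. They give
\begin{align*}
\p_r\bigl(\bar G_rJ_r[w_u]\bigr)&=\Psi_r[w_u,w_r]+O(K^C\eps^{-1/2}),\\
\p_r\Psi_r[w_u,w_{r_1}]&=O(K^C\eps^{-3/2}),\\
\p_r\bigl(\bar G_rJ_r[\eta^0_u]\bigr)&=O(K^C\eps^{-1/2}).
\end{align*}
Also $J_{u_-}[\eta_u^0-\eta^0_{u_-}]=O(\eps)$, because $a_0$ is smooth and $\ell_u-\ell_{u_-}$ has total variation at most $2\eps$. Integrating over intervals of length at most $2\eps$, we obtain
\begin{equation}\label{e:taylor}
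\p_u\bar\Theta=I(u)+X(u)+\bar G_{u_-}J_{u_-}[\eta^0_{u_-}]+\bar g+O(K^C\eps^{1/2}),
\end{equation}
where
\[
X(u)=\int_{u_-}^u\Psi_{u_-}[w_u,w_r]\,dr=O(K^C).
\]

Set $Y(u)=\chi(u_-,v)\bigl(X(u)-\E[X(u)\,|\,\cF_{u_-}]\bigr)$. The bound on $X$ and the crude bound give the required estimate on $Y$.

It remains to compute the conditional mean of $X(u)$ on $\{\chi(u_-,v)=1\}$. All fields are now evaluated on the line $u_-$, so they are $\cF_{u_-}$-measurable. We insert \eqref{e:Jprime} and apply Lemma~\ref{l:cov}. This replaces the tensor $J[w_r]\otimes J[w_u]$, integrated over $r$, by $\frac12\Sigma+AeA^*$, where $\|e\|_{C^{3/4}}\lesssim K^C\eps^{1/8}$. In the curvature term, the error is
\[
\sum_{i,j}\int_0^ve_{ij}\,dU^{ij},\qquad U^{ij}=\int_0^\cdot A^{-1}R(d\gamma,A_i)A_j ,
\]
where the $A_i$ are the columns of $A$. Since $\tn{\gamma_{u_-}}_v\le K$, Lemma~\ref{l:gub} gives $\|U^{ij}\|_{C^{1/2}}\lesssim K^C$. By Young's estimate, the error is $O(K^C\eps^{1/8})$. Consequently,
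\begin{align*}
\E[X(u)\,|\,\cF_{u_-}]={}&\tfrac12\bar G'\langle\Sigma\rangle+\tfrac12\bar G\,S\langle\Sigma\rangle\\
&+\bar GA\int_0^vA^{-1}\Bigl(\tfrac12R\langle\Sigma\rangle\,d\gamma+c_\varrho\on\nabla_{\sigma_l}\sigma_l\,dy\Bigr)+O(K^C\eps^{1/8}).
\end{align*}
On the other hand,
\[
J_{u_-}[\eta^0_{u_-}]=A\Bigl(a_0+\int_0^vA^{-1}\bigl(\on(F-c_\varrho\nabla_{\sigma_l}\sigma_l)\,dy-\lambda\,d\gamma\bigr)\Bigr).
\]
The two terms containing $c_\varrho$ cancel. By \eqref{e:aux} and \eqref{e:Hb},
\[
\E[X(u)\,|\,\cF_{u_-}]+\bar G_{u_-}J_{u_-}[\eta^0_{u_-}]=b(u_-,v)+O(K^C\eps^{1/8}).
\]
Together with \eqref{e:taylor}, this shows that the remainder $\cE(u)$ defined by \eqref{e:exp} is $O(\eps^{1/16})$ on $\Omega_\eps$. The crude bound covers the complement.
\end{proof}

\section{Control of the classical solutions}\label{s:bounds}

We now prove Proposition~\ref{p:consistent}. The first step is to integrate the terms of \eqref{e:exp} in time. Throughout, $p\ge2$.

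\begin{lemma}\label{l:int}
Fix $v$, and let $f$ be a measurable process such that $f(r)$ is $\cF_{r_-}$-measurable. For $0\le s<s'\le T$, with suprema taken over $r\in[s,s']$,
\begin{align*}
\Bigl\|\int_s^{s'}fI\,dr\Bigr\|_p&\le C\sqrt p\,|s'-s|^{1/2}\sup_r\|f(r)\|_p,\\
\Bigl\|\int_s^{s'}f\,(Y+\cE)\,dr\Bigr\|_p&\le C_p\,\eps^{1/16}|s'-s|^{1/2}\sup_r\|f(r)\|_{2p}.
\end{align*}
\end{lemma}

\begin{proof}
Let $h_l(r,y)=\mathbf 1_{[s,s']\times[0,v]}(r,y)\,\on(r,y)\,f(r)\,H_l(r_-,y,v)$. The value of $\check\varrho_\eps*h_l$ at $(r,y)$ only involves $h_l(r',\cdot)$ for $r'\le r+\eps$, so it is $\cF_r$-measurable. The stochastic Fubini theorem gives
\begin{equation}\label{e:fubini}
\int_s^{s'}fI\,dr=\iint(\check\varrho_\eps*h_l)\,dW^l .
\end{equation}
Since $H_l$ is bounded, $\|\check\varrho_\eps*h_l\|_{L^2(\R^2)}^2\lesssim\int_s^{s'}|f|^2\,dr$. The first bound follows from the Burkholder--Davis--Gundy inequality, whose constant is $O(\sqrt p)$.

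For fixed $\theta\in[0,2\eps)$, the variables $(fY)(s+\theta+2k\eps)$, $k\ge0$, are martingale differences. We apply Burkholder's inequality to their sum and then integrate over $\theta$. This yields
\[
\Bigl\|\int_s^{s'}fY\,dr\Bigr\|_p\le C_p\sqrt{\eps|s'-s|}\,\sup_r\|(fY)(r)\|_p .
\]
The second bound now follows from Proposition~\ref{p:exp} and H\"older's inequality.
\end{proof}

\subsection{Moments of the drift}

For $\tau\in[0,2T]$, let
\[
\mu_p(\tau)=\sup\bigl\{\|\chi\beta\|_p+\|\chi\bar\beta\|_p\ \text{ at }(u,v)\in Q\ :\ u+v\le\tau\bigr\}.
\]
This is finite by \eqref{e:crude}. Since $\chi$ is monotone,
\[
\chi(u,v)|\bar\beta(u,v)|\le C+\Bigl|\int_0^u\chi(r_-,v)\,\p_r\bar\beta(r,v)\,dr\Bigr| .
\]
We insert \eqref{e:exp} and use Lemma~\ref{l:int} with $f(r)=\chi(r_-,v)$. Since $|b|\lesssim1+|\beta|$ and $\bar g$ is bounded, this and its mirror image give
\[
\mu_p(\tau)\le C\sqrt p+C_p\eps^{1/16}+C\int_0^\tau\mu_p(\tau')\,d\tau' .
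\]
By Gronwall's lemma,
\begin{equation}\label{e:mu}
\mu_p(2T)\le C\sqrt p+C_p\eps^{1/16}.
\end{equation}

\subsection{Recovery of the rough path norms}

Fix $v$. We write $\phi_{s,s'}$ and $\mathbb X_{s,s'}$ for the increments and the iterated integrals of the path $\phi(\cdot,v)$. Let $f$ be as in Lemma~\ref{l:int}, and assume that $f(r)=0$ whenever $\chi(r_-,v)=0$. Then \eqref{e:exp}, Lemma~\ref{l:int} and \eqref{e:mu} give
\begin{equation}\label{e:fint}
\Bigl\|\int_s^{s'}f\otimes\p_r\phi\,dr\Bigr\|_p\le C_p|s'-s|^{1/2}\sup_r\|f(r)\|_{2p}.
\end{equation}
Conditionally on $\cF_{r_-}$, the term $I(r)$ is a centred Gaussian, with variance $O(\eps^{-1})$ by \eqref{e:Gamma}. Therefore we also have
\begin{equation}\label{e:point}
\|\chi(r_-,v)\,\p_r\phi(r,v)\|_p\le C_p\eps^{-1/2}.
\end{equation}
The choice $f(r)=\chi(r_-,v)$ in \eqref{e:fint} gives
\begin{equation}\label{e:level1}
\|\chi(s',v)\,\phi_{s,s'}\|_p\le C_p|s'-s|^{1/2}.
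\end{equation}

For the iterated integral, put $r_*=\max(r_-,s)$. On $\{\chi(s',v)=1\}$,
\[
\mathbb X_{s,s'}=\int_s^{s'}\chi(r_-,v)\,\phi_{s,r_*}\otimes\p_r\phi\,dr+\int_s^{s'}\chi(r_-,v)\,\phi_{r_*,r}\otimes\p_r\phi\,dr .
\]
The factor $\chi(r_-,v)\phi_{s,r_*}$ is $\cF_{r_-}$-measurable. So the first integral has $L^p$-norm at most $C_p|s'-s|$, by \eqref{e:fint} and \eqref{e:level1}. By \eqref{e:point} and the monotonicity of $\chi$, we have $\|\chi(r_-,v)\phi_{r_*,r}\|_{2p}\le C_p\eps^{1/2}$. Using \eqref{e:point} once more, the second integral obeys the same bound. Hence
\begin{equation}\label{e:level2}
\|\chi(s',v)\,\mathbb X_{s,s'}\|_p\le C_p|s'-s| .
\end{equation}
The constants in \eqref{e:level1} and \eqref{e:level2} do not involve $K$. This lets us remove the localisation.

\begin{lemma}\label{l:chi}
With overwhelming probability, $\chi(T,T)=1$.
\end{lemma}

\begin{proof}
Let $\mathcal G=\eps^{30}\mathbb Z\cap[0,T]$. We apply Chebyshev's inequality to \eqref{e:level1} and \eqref{e:level2} with large $p$, and take a union bound. With overwhelming probability, $\Xi\le\eps^{-3}$ and
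\begin{equation}\label{e:grid}
|\phi_{s,s'}|+|\mathbb X_{s,s'}|^{1/2}\le\tfrac14K|s'-s|^{1/2}
\end{equation}
for all $s<s'$ and $v$ in $\mathcal G$ with $\chi(s',v)=1$, together with the mirror image. We work on this event.

The largest of the norms in the definition of $\chi(\tau,\tau)$ is a continuous non-decreasing function of $\tau$, which vanishes at $0$. Let $\tau\le T$ be maximal with $\chi(\tau,\tau)=1$, and let $s<s'$ and $v$ be arbitrary points of $[0,\tau]$.

If $|s'-s|\le\eps^7$, then \eqref{e:grid} follows from \eqref{e:crude}. Otherwise we round $s,s',v$ down to points of $\mathcal G$, where \eqref{e:grid} applies. By \eqref{e:crude}, the rounding changes $\phi_{s,s'}$ and $\mathbb X_{s,s'}$ by $O(\eps^{20})$. So \eqref{e:grid} holds at the original points with $\frac12K$ in place of $\frac14K$. Together with the mirror image, this shows that all the norms defining $\chi(\tau,\tau)$ are at most $\frac12K$. By continuity, $\tau=T$.
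\end{proof}

\subsection{The defect}

\begin{proof}[Proof of Proposition~\ref{p:consistent}]
By Lemma~\ref{l:chi} and the crude bound, we may remove $\chi$ from \eqref{e:mu}. This proves \eqref{e:beta} and admissibility. We may also remove it from \eqref{e:level1}, since $|\phi_{s,s'}|\lesssim\Xi|s'-s|$. With the mirror image, this proves \eqref{e:holder}.

Next we integrate \eqref{e:exp} over $[0,u]$, apply Lemma~\ref{l:int} with $f=1$, and remove $\chi$ in the same way. We obtain
\[
\bar\Theta(u,v)=\bar\Theta_0(v)+\int_0^uI(r)\,dr+\int_0^u\bigl(b(r_-,v)+\bar g(r,v)\bigr)\,dr+O(\eps^{1/16})
\]
in $L^2(\Omega)$, uniformly on $Q$. Replacing $b(r_-,v)$ by $b(r,v)$ only changes the integral near its endpoints, by $O(\eps)$ in $L^2(\Omega)$.

It remains to compare \eqref{e:fubini}, for $f=1$ and $[s,s']=[0,u]$, with the stochastic integral in \eqref{e:Ito}. The two integrands are
\[
\check\varrho_\eps*h_l\qquad\text{and}\qquad\mathbf 1_{[0,u]\times[0,v]}\,\on\,H_l(\cdot,\cdot,v).
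\]
Both are bounded and supported in a fixed bounded set. On $\Omega_\eps\cap\{\chi(T,T)=1\}$, Lemma~\ref{l:der} and Proposition~\ref{p:expr} show that $|\p_rH_l|\lesssim K^C\eps^{-1/2}$. They also show that $H_l$ is $\frac12$-H\"older in $y$ with constant $O(K^C)$. On this event, the integrands therefore differ by $O(K^C\eps^{1/2})$ at all points at distance more than $2\eps$ from the boundary of $([0,u]\times[0,v])\cap\{\on=1\}$. The other points form a set of area $O(\eps)$. By the It\^o isometry, the difference of the two stochastic integrals tends to $0$ in $L^2(\Omega)$, uniformly on $Q$.
\end{proof}

\section{Stability of the limiting equation}\label{s:stab}

The drift $b$ is not globally Lipschitz, since it contains products of $\beta$ with bounded components. The Gaussian moments \eqref{e:beta} allow us to use Yudovich's argument \cite{Yud} instead of Gronwall's lemma.

\begin{proof}[Proof of Proposition~\ref{p:stable}]
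Let $\delta_k(\tau)$ be the supremum, over $(u,v)\in Q$ with $u+v\le\tau$, of the squared $L^2(\Omega)$-distance between the $k$th pairs of the two sequences. These functions are non-decreasing and uniformly bounded.

We subtract the two versions of \eqref{e:Ito}. The function $H_l(r,y,v)$ depends in a Lipschitz way on the values of the fields at $(r,v)$ and $(r,y)$, where $y\le v$. By the It\^o isometry, the second moment of the difference of the stochastic integrals is at most $C\int_0^u\delta_k(r+v)\,dr$.

Let $\Delta$ be the difference of the bounded components at a given point. Let $\beta$ belong to the first pair and $\tilde\beta$ to the second. The difference of the drifts $b+\bar g$ is at most
\[
C|\beta-\tilde\beta|+C(1+|\beta|)|\Delta| .
\]
Since $\Delta$ is bounded, H\"older's inequality gives, for $p\ge2$,
\[
\E|\beta|^2|\Delta|^2\le C\|\beta\|_{2p}^2\,\bigl(\E|\Delta|^2\bigr)^{1-1/p}.
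\]
The same bounds hold for the mirror image.

Put $\delta=\limsup_k\delta_k$. We use \eqref{e:beta}, the convergence of the defects, the boundedness of $\delta_k$, and the reverse Fatou lemma. They give
\[
\delta(\tau)\le Cp\int_0^\tau\delta(\tau')^{1-1/p}\,d\tau'\qquad\text{for all }p\ge2,
\]
with $C$ independent of $p$. If $\delta$ vanishes on $[0,\tau_0]$, this implies $\delta(\tau)\le(C(\tau-\tau_0))^p$ for $\tau\ge\tau_0$. Letting $p\to\infty$, we see that $\delta$ vanishes up to $\tau_0+1/(2C)$. After finitely many steps, $\delta(2T)=0$.
\end{proof}

\appendix
\section{Gaussian computations}

\subsection{Iterated integrals of the noise}

\begin{proof}[Proof of Lemma~\ref{l:noise}]
The bound on $\Xi$ follows from its moments. For the other bounds, first fix all the parameters. By \eqref{e:Gamma},
\begin{equation}\label{e:covint}
\eps\sup_r\iint_{[s,s']^2}|\Gamma_\eps(r,y-y')|\,dy\,dy'\lesssim|s'-s| .
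\end{equation}
Hence $\sqrt\eps(w_{r_1})_{s,s'}$ has variance $O(|s'-s|)$. By Wick's formula, the second moment of $\eps\int_s^{s'}(w_{r_1})_{s,y}\otimes dw_{r_2}$ is a sum over three pairings. Each is bounded by a constant times the square of the left side of \eqref{e:covint}. By Gaussian hypercontractivity, these two variables have $L^p$-norms at most $C_p|s'-s|^{1/2}$ and $C_p|s'-s|$.

If $r_1\ge r+\eps$, then $w_{r_1}$ is independent of $\gamma_r$. Conditionally on $\gamma_r$, the integral in the second assertion is then a centred Gaussian. By \eqref{e:covint}, its variance is at most $C|s'-s|\sup_{y\in[s,s']}|(\gamma_r)_{s,y}|^2$.

For fixed parameters, each of the required inequalities therefore holds with overwhelming probability, uniformly in the parameters, even with $K/4$ in place of $K$. By a union bound, they hold simultaneously on an $\eps^{30}$-net of the parameters.

Now assume that $\Xi\le\eps^{-3}$. If $|s'-s|\le\eps^7$, the inequalities follow directly from $|\p_yw_r|\le\Xi$. If $|s'-s|>\eps^7$, the bounds to be proved are at least $\eps^{11}$. By \eqref{e:crude}, all the increments, integrals and suprema involved are Lipschitz in the parameters, with constant $O(\eps^{-9})$. This includes the dependence on $r_1$ and $r_2$, because $\on(r,\cdot)$ is Lipschitz in $r$ with values in $L^1$. So the inequalities extend from the net to all parameters.
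\end{proof}

\subsection{Covariances}

\begin{lemma}\label{l:cov}
Let $(u,v)\in Q$ and write $\E_-=\E[\,\cdot\,|\,\cF_{u_-}]$. Evaluate $\gamma$, $A$, $q$ and $J$ on the line $u_-$. On the event $\{\chi(u_-,v)=1\}$ one has, for $y\in[0,v]$,
\[
\int_{u_-}^u\E_-\bigl[J[w_r](y)\otimes J[w_u](y)\bigr]\,dr=A(y)\bigl(\tfrac12q(y)+e(y)\bigr)A(y)^*,
\]
where $\|e\|_{C^{3/4}([0,v])}\lesssim K^C\eps^{1/8}$. Moreover,
\[
\int_{u_-}^u\E_-\Bigl[\int_0^vA^{-1}\nabla_{J[w_r]}\sigma_l\,dw^l_u\Bigr]dr=c_\varrho\int_0^v\on A^{-1}\nabla_{\sigma_l}\sigma_l\,dy+O(K^C\eps^{1/2}).
\]
\end{lemma}

\begin{proof}
For $r\in[u_-,u]$ we have
\[
\E_-\bigl[\xi^k_\eps(r,y_1)\,\xi^l_\eps(u,y_2)\bigr]=\delta_{kl}\,\Gamma_\eps(u-r,y_2-y_1).
\]
Indeed, if $r\ge u-\eps$, the pair of factors is independent of $\cF_{u_-}$. If $r<u-\eps$, both sides vanish, since the second factor is centred and independent of $\cF_r$.

Let $\hat\sigma_l=A^{-1}\sigma_l(\gamma)$. It is bounded. By Lemma~\ref{l:gub}, both $A$ and $\hat\sigma_l$ are $\frac12$-H\"older on $[0,v]$, with constant $O(K^C)$. The first identity holds with
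\[
\tfrac12q(y)+e(y)=\int_0^y\!\!\int_0^y\!\!\int_{u_-}^u\hat\sigma_l(y_1)\otimes\hat\sigma_l(y_2)\,\on(r,y_1)\on(u,y_2)\,\Gamma_\eps(u-r,y_2-y_1)\,dr\,dy_1\,dy_2 .
\]
Suppose that $y_2$ is at distance more than $3\eps$ from each of $0$, $y$ and $T-u$. By \eqref{e:Gamma}, the integral over $(r,y_1)$ then equals
\[
\tfrac12\on(u_-,y_2)\,\hat\sigma_l(y_2)\otimes\hat\sigma_l(y_2)+O(K^C\eps^{1/2}).
\]
The other values of $y_2$ form a set of measure $O(\eps)$, on which this integral is bounded. Comparing with \eqref{e:aux}, we get $\sup|e|\lesssim K^C\eps^{1/2}$. Since $\Gamma_\eps$ is bounded in $L^1$, the function $e$ is also Lipschitz with constant $O(1)$. Interpolation between these two bounds gives the bound in $C^{3/4}$.

The left side of the second identity equals
\[
\int_0^v\on(u,y)\,A^{-1}(y)\int_0^y\!\!\int_{u_-}^u\bigl(\nabla_{A(y)\hat\sigma_l(y_1)}\sigma_l\bigr)(\gamma(y))\,\on(r,y_1)\,\Gamma_\eps(u-r,y-y_1)\,dr\,dy_1\,dy .
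\]
Now only the quadrant $\{u-r>0,\ y-y_1>0\}$ contributes, and $\Gamma_\eps$ has mass $c_\varrho$ there. On the support of the integrand, $A(y)\hat\sigma_l(y_1)=\sigma_l(\gamma(y))+O(K^C\eps^{1/2})$. We conclude as before, treating separately the values of $y$ within $3\eps$ of $0$ or $T-u$.
\end{proof}

\end{document}
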